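\documentclass[envcountsame]{llncs}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\order}{\sqsubseteq}
\newcommand{\LUB}{\bigsqcup}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\df}{\mathsf{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\stp}{st}

\begin{document}

\title{An Orthomodular Lattice Without a Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subtitle{What Freely Generated Suprema Identify}
\institute{}
\maketitle

\begin{abstract}
It is a long-standing question whether every orthomodular lattice can be embedded into a complete one. Several particular completions are known to destroy the orthomodular law, but this does not exclude others.

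We state our calculations in a free completion under suprema of increasing sequences, which resembles the partiality monad of Altenkirch, Danielsson and Kraus. We show that the answer is no. There is a countable modular ortholattice that cannot be embedded into any $\sigma$-complete orthomodular lattice or poset, nor into any effect algebra in which increasing sequences have suprema. For lattices of subspaces over a Euclidean ordered field we show that the free completion forgets exactly the infinitesimal angles. We also give applications to varieties and to Baer $*$-rings.
\end{abstract}

\section{Introduction}

Orthomodular lattices are the algebraic models of quantum logic. The motivating example, the lattice of closed subspaces of a Hilbert space, is complete, and at least countable joins are needed as soon as one wants to discuss observables or probability measures. Every Boolean algebra is a subalgebra of a complete Boolean algebra, and the same is true of ortholattices. The \emph{completion problem} asks whether every orthomodular lattice is a subalgebra of a complete orthomodular lattice. It is one of the basic open problems of the subject; see the surveys by Bruns and Harding~\cite{BH} and by Harding and Wang~\cite{HW}.

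The obvious candidate is the completion by cuts. Bruns, Greechie, Harding and Roddy showed that it works in any variety generated by a finite orthomodular lattice~\cite{BGHR}, but it does not work in general. The standard example, due to Adams~\cite{Adams}, is the lattice $\LL(V)$ of finite-dimensional subspaces of an incomplete inner product space $V$ and their orthogonal complements. By a theorem of Amemiya and Araki~\cite{AA}, its completion by cuts is not orthomodular. Harding gave further examples~\cite{Harding91}, and showed that the canonical completion can fail as well~\cite{Harding98}. It is also known that one cannot ask for the embedding to preserve all existing joins, and Kaplansky's theorem on complete modular ortholattices~\cite{Kaplansky} implies that one cannot ask for modularity to be preserved (see~\cite{BH,HW}).

These results leave the problem itself open. Indeed, Adams's lattice does embed into a complete orthomodular lattice, namely that of the Hilbert space obtained by completing $V$. A negative answer has to deal with all completions at once, including those in which atoms are split and existing infinite joins are changed.

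We phrase the problem in terms of a free completion, which has a counterpart in type theory. Altenkirch, Danielsson and Kraus~\cite{ADK} construct the partiality monad as a \emph{quotient inductive-inductive type}. Its elements are not represented by sequences, ideals or cuts. Instead, the supremum of an increasing sequence is a constructor, the order is generated at the same time as the elements, and antisymmetry supplies the equalities. They then characterise the order by mapping into a concrete algebra, and conclude that the generators remain distinct. We define an analogous object for structures with a partial orthogonal sum. If any completion contains the given lattice, then the freely generated one does. Thus it suffices to derive, from the constructors, one inequality between generators that is false in the lattice.

We give such a derivation. It rests on the fact that a supremum does not change when its sequence is delayed by one step, and it yields the following result.

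\begin{theorem}\label{thm:main}
There is a countable modular ortholattice which has no embedding into any effect algebra in which every increasing sequence has a supremum. In particular, it is not a subalgebra of any complete or $\sigma$-complete orthomodular lattice, and it has no embedding into a $\sigma$-complete orthomodular poset.
\end{theorem}

The lattice is again of the form $\LL(V)$, now over a non-Archimedean field. The closest earlier result in spirit is Sol\`er's theorem~\cite{Soler}: if the orthogonally closed subspaces of a Hermitian space form an orthomodular lattice, and the space contains an infinite orthonormal sequence, then it is a real, complex or quaternionic Hilbert space. That theorem is about the completion by cuts, whose elements consist of vectors, and we do not use it. The device of bracketing an infinite sum in two ways is much older, and is familiar from the Eilenberg--Mazur swindle.

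Section~\ref{sec:background} recalls the structures involved. In Sect.~\ref{sec:free} we define the free completion and prove Theorem~\ref{thm:main}. In Sect.~\ref{sec:hilbert} we determine the order between the generators when the field is Euclidean, and deduce that a completion then exists exactly if the field is Archimedean. Section~\ref{sec:applications} contains applications, and Sect.~\ref{sec:discussion} some remaining questions.

\subsubsection*{Metatheory.}
We work in ZFC, the setting in which the problem is usually posed, and no knowledge of type theory is required. The proofs have not been formalised.

\section{Background: Orthomodular Lattices and Effect Algebras}\label{sec:background}

An \emph{ortholattice} is a bounded lattice with an order-reversing involution $a\mapsto a'$ such that $a'$ is a complement of $a$. It is \emph{orthomodular} if $a\order b$ implies $b=a\vee(b\wedge a')$; every modular ortholattice is orthomodular~\cite{Kalmbach}. An \emph{orthomodular poset} is defined in the same way, except that $a\vee b$ is only required to exist when $a$ and $b$ are \emph{orthogonal}, meaning $a\order b'$. It is \emph{$\sigma$-complete} if every sequence of pairwise orthogonal elements has a join.

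Our argument needs much less than this. An \emph{effect algebra}~\cite{FB} is a partial commutative monoid $(E,\oplus,0)$ with an element $1$, such that for every $a$ there is a unique $a'$ with $a\oplus a'=1$, and such that $a\oplus 1$ is defined only for $a=0$. We allow $0=1$. One writes $a\order b$ if $a\oplus c=b$ for some $c$. We use the following standard facts~\cite{FB}:
\begin{itemize}
\item The sum is cancellative and $\order$ is a partial order. The element $c$ above is therefore unique, and is written $b\ominus a$. It equals $(a\oplus b')'$.
\item The map $a\mapsto a'$ is an order-reversing involution, and $a\oplus b$ is defined if and only if $a\order b'$.
\item The map $a\mapsto a\oplus b$ is an order isomorphism from $[0,b']$ onto $[b,1]$.
\end{itemize}
Every orthomodular poset is an effect algebra with the same order, where $\oplus$ is the join of orthogonal elements. Another example is the real interval $[0,1]$ under addition.

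A \emph{morphism} of effect algebras preserves $1$ and all defined sums, and hence also $0$, complements and the order. An \emph{embedding} is a morphism $h$ for which $h(a)\order h(b)$ implies $a\order b$. An injective homomorphism of orthomodular lattices is an embedding in this sense.

We call an effect algebra \emph{$\omega$-complete} if every increasing sequence $(a_n)$ has a least upper bound $\LUB_n a_n$. A $\sigma$-complete orthomodular poset is $\omega$-complete: take the join of $a_0$ and the differences $a_{n+1}\ominus a_n$. Thus the second sentence of Theorem~\ref{thm:main} follows from the first.

An \emph{inner product space} over an ordered field $K$ is a vector space $V$ with a positive definite symmetric bilinear form $\ip{-}{-}$. For subspaces, the notation $Y\oplus Z$ always means that $Y$ and $Z$ are orthogonal. If $F\subseteq V$ is finite-dimensional, then $F$ has an orthogonal basis, so $V=F\oplus F^\perp$. We define
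\[
 \LL(V)=\{\,F,\ F^\perp \mid F\subseteq V\text{ a finite-dimensional subspace}\,\}.
\]
Any finitely many elements of $\LL(V)$ belong, for some finite-dimensional $F$, to
\[
 \LL_F=\{\,G,\ G\oplus F^\perp \mid G\subseteq F\text{ a subspace}\,\}\subseteq\LL(V).
\]
The set $\LL_F$ is closed under sums, intersections and orthogonal complements. Hence $\LL(V)$ is a sublattice of the lattice of all subspaces, and is a modular ortholattice. We write $P_A$ for the orthogonal projection onto $A\in\LL(V)$. Note that $\LL_F$ has finite height, so every finitely generated subalgebra of $\LL(V)$ is complete.

\section{The Free \texorpdfstring{$\omega$}{omega}-Completion}\label{sec:free}

We first define the completion of an arbitrary effect algebra. Then we specialise to $\LL(V)$, and use suprema to assign an element to each subspace of countable dimension. Finally we show that two different hyperplanes are assigned the same element.

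\subsection{The Definition and Its Universal Property}

Let $L$ be an effect algebra. In the style of~\cite{ADK}, we generate a set $\widehat L$ and a relation $\order$ on it simultaneously. The elements come from four constructors:
\begin{alignat*}{2}
 \eta &: L\to\widehat L &\qquad
 \oplus &: \textstyle\prod_{a,b:\widehat L}\,(a\order b')\to\widehat L\\
 (-)' &: \widehat L\to\widehat L &
 \textstyle\LUB &: \textstyle\bigl(\sum_{s:\N\to\widehat L}\prod_{n:\N}s_n\order s_{n+1}\bigr)\to\widehat L
\end{alignat*}
The remaining rules say that $\widehat L$ is an effect algebra whose order is $\order$, that $\eta$ is a morphism, and that $\LUB$ produces least upper bounds. Both $\oplus$ and $\LUB$ take inequalities as arguments. New inequalities thus give rise to new elements, and these, through cancellation and antisymmetry, to new equalities. The precise definition is by a universal property.

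\begin{definition}[completion algebras]
A \emph{completion algebra} over $L$ is an $\omega$-complete effect algebra $E$ with a morphism $h:L\to E$. A morphism from $(E,h)$ to $(E_1,h_1)$ is a morphism of effect algebras $f:E\to E_1$ that preserves $\LUB$ and satisfies $f\circ h=h_1$. The \emph{free $\omega$-completion} $(\widehat L,\eta)$ is the initial completion algebra.
\end{definition}

The map $h$ is not required to preserve any suprema that exist in $L$. In ZFC the initial algebra exists for the usual reason. Products and equalisers of completion algebras are computed as in sets, and the closure of $h(L)$ under $(-)'$, $\oplus$ and $\LUB$ is a completion algebra with at most $(|L|+2)^{\aleph_0}$ elements. So Freyd's initial object theorem applies~\cite[Sect.~V.6]{MacLane}.

By initiality, $\eta(a)\order\eta(b)$ holds if and only if $h(a)\order h(b)$ holds in every completion algebra. In particular, $L$ has an embedding into some $\omega$-complete effect algebra if and only if $\eta$ is an embedding, and similarly for injective morphisms. Each calculation that we make in $\widehat L$ can also be read directly in an arbitrary completion algebra.

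We did not include a rule relating $\oplus$ and $\LUB$, because of the following well-known fact.

\begin{lemma}\label{lem:continuity}
Let $(a_n)$ and $(b_n)$ be increasing sequences in an $\omega$-complete effect algebra, and assume that every $a_n\oplus b_n$ is defined. Then $(\LUB_n a_n)\oplus(\LUB_n b_n)$ is defined and equals $\LUB_n(a_n\oplus b_n)$.
\end{lemma}
\begin{proof}
Put $a=\LUB_n a_n$, and suppose first that $b_n=b$ is constant. From $a_n\order b'$ we get $a\order b'$, so $a\oplus b$ is defined, and it is an upper bound of the $a_n\oplus b$. If $c$ is another upper bound, then $a_n\order c\ominus b$ for all $n$. Hence $a\order c\ominus b$, that is, $a\oplus b\order c$.

In general, $a_n\oplus b_m$ is defined and lies below $a_k\oplus b_k$, where $k=\max(n,m)$. Applying the special case once in each argument gives
\[
 \textstyle a\oplus\LUB_m b_m=\LUB_m\LUB_n(a_n\oplus b_m)=\LUB_k(a_k\oplus b_k),
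\]
as required. \qed
\end{proof}

\subsection{Subspaces of Countable Dimension}

From now on $V$ is an inner product space over an ordered field $K$, and we calculate in the free $\omega$-completion of $\LL(V)$. The letters $X$, $Y$ and $Z$ denote subspaces of $V$ of at most countable dimension. All spans and sums are algebraic.

Write $X$ as the union of an increasing sequence of finite-dimensional subspaces $F_n$, and define
\[
 [X]=\textstyle\LUB_n\eta(F_n).
\]
Every finite-dimensional subspace of $X$ is contained in some $F_n$. Hence $[X]$ is the least upper bound of all $\eta(F)$ with $F\subseteq X$ finite-dimensional, and by antisymmetry it does not depend on the sequence.

\begin{lemma}\label{lem:additive}
The assignment $X\mapsto[X]$ is monotone and agrees with $\eta$ on finite-dimensional subspaces. If $X\subseteq A\in\LL(V)$, then $[X]\order\eta(A)$. Furthermore $[Y\oplus Z]=[Y]\oplus[Z]$.
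\end{lemma}
\begin{proof}
Only the last claim is not immediate. If $(F_n)$ exhausts $Y$ and $(G_n)$ exhausts $Z$, then $(F_n\oplus G_n)$ exhausts $Y\oplus Z$. We have $\eta(F_n\oplus G_n)=\eta(F_n)\oplus\eta(G_n)$, so Lemma~\ref{lem:continuity} applies. \qed
\end{proof}

A hyperplane of $X$ need not have an orthogonal complement in $X$. In the completion, however, we can always form the difference.

\begin{definition}[defect]
The \emph{defect} of a linear functional $\beta$ on $X$ is
\[
 \df(X,\beta)=[X]\ominus[X\cap\ker\beta].
\]
We use the same notation if $\beta$ is defined on a larger space.
\end{definition}

\begin{lemma}\label{lem:defect}
If $X=Y\oplus Z$ and $\beta$ vanishes on $Z$, then $\df(X,\beta)=\df(Y,\beta)$.
\end{lemma}
\begin{proof}
We have $X\cap\ker\beta=(Y\cap\ker\beta)\oplus Z$. Lemma~\ref{lem:additive} gives
\[
 [X]=[Y]\oplus[Z]=\df(Y,\beta)\oplus[Y\cap\ker\beta]\oplus[Z]
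 =\df(Y,\beta)\oplus[X\cap\ker\beta],
\]
and the claim follows by cancellation. \qed
\end{proof}

\subsection{A Lattice That Does Not Embed}\label{sec:counterexample}

Suppose that $X$ has an orthonormal basis $e_0,e_1,\dots$. Define three functionals on $X$ by listing their values on this basis:
\[
\begin{array}{c|rrrrrrrl}
 & \ e_0 & \ \ e_1 & \ \ e_2 & \ \ e_3 & \ \ e_4 & \ \ e_5 & \ \ e_6 & \ \cdots\\ \hline
 \alpha\ & 1&1&1&1&1&1&1&\ \cdots\\
 \beta\ & -1&1&-3&3&-5&5&-7&\ \cdots\\
 \gamma\ & 0&2&-2&4&-4&6&-6&\ \cdots
\end{array}
\]
That is, $\alpha(e_n)=1$, $\beta(e_n)=b_n$ and $\gamma=\beta+\alpha$, where
\[
 b_{2n}=-(2n+1),\qquad b_{2n+1}=2n+1.
\]
We group the basis vectors into pairs, once starting from $e_0$ and once with a delay of one step. With $n$ ranging over $\N$, put
\begin{align*}
 Y_0&=\spn\{e_{2n}-e_{2n+1}\}, & Z_0&=\spn\{e_{2n}+e_{2n+1}\},\\
 Y_1&=\spn\{e_{2n+1}-e_{2n+2}\}, & Z_1&=\spn\{e_0,\ e_{2n+1}+e_{2n+2}\}.
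\end{align*}
Then $X=Y_0\oplus Z_0=Y_1\oplus Z_1$.

\begin{lemma}\label{lem:delay}
In this situation $\df(X,\beta)=\df(X,\gamma)=\df(Y_1,\beta)$. In particular, $[\ker\beta]=[\ker\gamma]$.
\end{lemma}
\begin{proof}
Let $H=\ker\alpha$. It contains $Y_0$ and $Y_1$, so $H=Y_i\oplus(Z_i\cap H)$ for $i=0,1$. The functional $\beta$ vanishes on $Z_0$, the functional $\gamma$ vanishes on $Z_1$, and the two agree on $H$. Four applications of Lemma~\ref{lem:defect} give
\[
 \df(X,\beta)=\df(Y_0,\beta)=\df(H,\beta)=\df(H,\gamma)=\df(Y_1,\gamma)=\df(X,\gamma).
\]
Since $Y_1\subseteq H$, we also have $\df(Y_1,\gamma)=\df(Y_1,\beta)$. The last claim follows by cancellation. \qed
\end{proof}

Over the reals this is unsurprising, because both hyperplanes are dense in $X$. Over a non-Archimedean field, one of them can be orthogonal to a vector to which the other is not.

\begin{corollary}\label{cor:obstruction}
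Assume that $V$ contains an orthonormal sequence $(e_n)$ and a vector $x$ with $\ip{x}{e_n}=b_n$ for all $n$. Then $\eta(Ke_0)\order\eta(x^\perp)$, although $Ke_0\not\subseteq x^\perp$. Hence $\LL(V)$ has no embedding into an $\omega$-complete effect algebra.
\end{corollary}
\begin{proof}
Let $X$ be the span of the $e_n$. We have $e_0\in\ker\gamma$ and $\ker\beta\subseteq x^\perp$, so Lemmas~\ref{lem:additive} and~\ref{lem:delay} give
\[
 \eta(Ke_0)\order[\ker\gamma]=[\ker\beta]\order\eta(x^\perp).
\]
On the other hand, $\ip{x}{e_0}=-1$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Let $K=\Q(t)$, ordered so that $t$ exceeds every integer. Let $V$ be the vector space with basis $x,e_0,e_1,\dots$, and give it the symmetric bilinear form for which the $e_n$ are orthonormal, $\ip{x}{e_n}=b_n$ and $\ip{x}{x}=t$. For $v=cx+\sum_{n<N}c_ne_n$ we get
\[
 \ip{v}{v}=c^2\Bigl(t-\sum_{n<N}b_n^2\Bigr)+\sum_{n<N}(c_n+cb_n)^2,
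\]
so the form is positive definite. The modular ortholattice $\LL(V)$ is countable, and Corollary~\ref{cor:obstruction} applies to it. \qed
\end{proof}

\section{Relation to the Hilbert Space Completion}\label{sec:hilbert}

In this section we find all inequalities that hold between generators. We assume throughout that $V$ is infinite-dimensional and that $K$ is \emph{Euclidean}, which means that its positive elements are squares. Every real closed field is an example. Vectors then have lengths $\norm v\in K$, and finite-dimensional subspaces have orthonormal bases.

An element $c\in K$ is \emph{finite} if $|c|\le n$ for some integer $n$, and \emph{infinitesimal} if $|c|\le 1/n$ for all integers $n\ge1$. In particular, $0$ is infinitesimal. Vectors $u$ and $v$ are \emph{infinitely close} if $\norm{u-v}$ is infinitesimal.

The argument has two parts. First we strengthen Lemma~\ref{lem:delay}, showing that a large class of functionals have defect $0$. Then we deduce that infinitely close unit vectors span lines with the same image, and use the universal property to show that this accounts for all new inequalities.

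\subsection{Divergent Functionals}

On a finite-dimensional subspace $F$, a functional $\beta$ has the form $\ip{r}{-}$ for a unique $r\in F$. We write $\norm{\beta}_F$ for $\norm r$. Its square is the sum of the squares of the values of $\beta$ on any orthonormal basis of $F$, and is therefore additive over orthogonal sums and monotone in $F$.

\begin{definition}
A functional $\beta$ is \emph{divergent} on $X$ if the elements $\norm\beta_F^2$, for finite-dimensional $F\subseteq X$, are all finite, but no integer bounds all of them.
\end{definition}

It is enough to check this along one sequence that exhausts $X$. If $\beta$ is divergent on $X$, then $X$ is infinite-dimensional, and by additivity $\beta$ is divergent on $X\cap F^\perp$ for every finite-dimensional $F\subseteq X$. The next lemma says that, up to isometry, there is only one divergent functional.

\begin{lemma}\label{lem:normal}
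If $\beta$ is divergent on $X$, then $X$ has an orthonormal basis $(u_n)_{n\in\N}$ with $\beta(u_n)=1$ for all $n$.
\end{lemma}
\begin{proof}
First we note that a divergent functional takes every finite value $c$ on some unit vector. Choose a unit vector $v$ with $\beta(v)>|c|$ and a unit vector $w\in\ker\beta$ orthogonal to $v$. With $\lambda=c/\beta(v)$, the vector $\lambda v+\sqrt{1-\lambda^2}\,w$ is as required.

Call a finite-dimensional $F\subseteq X$ \emph{balanced} if $\norm\beta_F^2=\dim F$. Every finite-dimensional $G\subseteq X$ is contained in a balanced subspace. Indeed, by adding finitely many orthogonal unit vectors on which $\beta$ vanishes, we can assume that $\dim G\ge\norm\beta_G^2$. Then we add a unit vector in $X\cap G^\perp$ on which $\beta$ has the value $(\dim G+1-\norm\beta_G^2)^{1/2}$.

It follows that $X$ is the union of balanced subspaces $0=F_0\subseteq F_1\subseteq\cdots$, and thus the orthogonal sum of the balanced subspaces $F_{k+1}\cap F_k^\perp$. So it suffices to find a suitable basis of a balanced subspace $F$. Let $(f_i)$ be any orthonormal basis of $F$, and let $r\in F$ represent $\beta$. The vectors $\sum_i f_i$ and $r$ have the same length, so the identity or a reflection of $F$ takes the first to the second. The images $u_i$ of the $f_i$ satisfy $\beta(u_i)=\ip{r}{u_i}=1$. \qed
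\end{proof}

\begin{lemma}\label{lem:dense}
If $\beta$ is divergent on $X$, then $[X\cap\ker\beta]=[X]$.
\end{lemma}
\begin{proof}
We first show that $\df(X,\beta)=\df(Y,\beta)$ whenever $X=Y\oplus Z$ and $\beta$ is divergent on both summands. Consider the configuration of Sect.~\ref{sec:counterexample} in an auxiliary space with a countably infinite orthonormal basis. The functional $e_n\mapsto b_n$ takes the values $(4n+4)/\sqrt2$ on the normalised basis of $Y_1$, and the values $-1,-\sqrt2,-\sqrt2,\dots$ on that of $Z_1$. So it is divergent on both. By Lemma~\ref{lem:normal} there are surjective isometries $Y_1\to Y$ and $Z_1\to Z$ that carry it to $\beta$. Their sum provides an orthonormal basis $(e_n)$ of $X$ for which $\beta(e_n)=b_n$ and $Y_1=Y$. Now Lemma~\ref{lem:delay} gives $\df(X,\beta)=\df(Y,\beta)$.

Let $d=\df(X,\beta)$ and $k\ge2$. Divide the basis of Lemma~\ref{lem:normal} into $k$ infinite parts, giving $X=X_1\oplus\dots\oplus X_k$. By the first paragraph, $d=\df(X_i,\beta)\order[X_i]$ for every $i$. The sum of the $[X_i]$ is defined, and hence so is the $k$-fold sum $kd$. Put $s=\LUB_k kd$. Lemma~\ref{lem:continuity} gives $s\oplus d=\LUB_k(k+1)d=s$, and therefore $d=0$. \qed
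\end{proof}

As a consequence, a vector can behave as if it were orthogonal to $X$ without being so.

\begin{lemma}\label{lem:adjoin}
If $x\in V$ and $\ip{x}{-}$ is divergent on $X$, then $[X+Kx]=\eta(Kx)\oplus[X]$.
\end{lemma}
\begin{proof}
Write $\beta=\ip{x}{-}$ and $t=\norm x^2$. For finite-dimensional $F\subseteq X$ we have $\norm\beta_F^2=\norm{P_Fx}^2\le t$, so $t$ is not finite. Since $\norm\beta_{Kx}^2=t$, it follows that $x\notin X$. Let $\psi$ be the functional on $X+Kx$ that agrees with $\beta$ on $X$ and vanishes at $x$.

Take a finite-dimensional $F\subseteq X$, and put $s=\norm\beta_F^2$ and $r=x-P_Fx$. Then $F+Kx=F\oplus Kr$, $\norm r^2=t-s$ and $\psi(r)=-s$. Thus
\[
 \norm\psi_{F+Kx}^2=s+\frac{s^2}{t-s}.
\]
The second summand is infinitesimal, so $\psi$ is divergent on $X+Kx$. Its kernel is the orthogonal sum $Kx\oplus(X\cap\ker\beta)$. Applying Lemma~\ref{lem:dense} to $\psi$ and to $\beta$, we obtain
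\[
 [X+Kx]=[\ker\psi]=\eta(Kx)\oplus[X\cap\ker\beta]=\eta(Kx)\oplus[X],
\]
as claimed. \qed
\end{proof}

\subsection{The Order Between Generators}

\begin{lemma}\label{lem:close}
If $u$ and $v$ are infinitely close unit vectors, then $\eta(Ku)=\eta(Kv)$.
\end{lemma}
\begin{proof}
We may assume that $\varepsilon=\norm{u-v}$ is not $0$. Put $x=u/\varepsilon$, $y=v/\varepsilon$ and $e_0=x-y$. Then $e_0$ is a unit vector, $\ip{x}{e_0}=1/2$ and $\ip{y}{e_0}=-1/2$.

We extend $e_0$ to an orthonormal sequence with $\ip{x}{e_n}=1$ for $n\ge1$. Let $F$ be the span of $e_0,\dots,e_{n-1}$, and put $r=x-P_Fx$. Since $\norm{P_Fx}$ is finite and $\norm x$ is not, we have $\norm r>1$. Choose a unit vector $w$ orthogonal to $F+Kx$, and set
\[
 e_n=\norm r^{-2}\,r+\sqrt{1-\norm r^{-2}}\;w.
\]
This is a unit vector orthogonal to $F$, and $\ip{x}{e_n}=1$.

Let $X$ be the span of the $e_n$. We also have $\ip{y}{e_n}=1$ for $n\ge1$, so both $\ip{x}{-}$ and $\ip{y}{-}$ are divergent on $X$. Moreover $X+Kx=X+Ky$. Lemma~\ref{lem:adjoin} gives $\eta(Kx)\oplus[X]=\eta(Ky)\oplus[X]$, and we cancel $[X]$. \qed
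\end{proof}

For the converse we map into a concrete algebra, as is done in~\cite{ADK}. The role that the type of propositions plays there is played here by the real interval $[0,1]$.

\begin{theorem}\label{thm:order}
For $A,B\in\LL(V)$ we have $\eta(A)\order\eta(B)$ if and only if $\ip{u}{w}$ is infinitesimal for all unit vectors $u\in A$ and $w\in B^\perp$.
\end{theorem}
\begin{proof}
For finite $c\in K$, let $\stp(c)=\sup\{q\in\Q\mid q\le c\}\in\R$. The map $\stp$ is additive and monotone, and its kernel consists of the infinitesimals. For a unit vector $u$, the map $\mu_u(C)=\stp(\norm{P_Cu}^2)$ therefore makes $[0,1]$ a completion algebra over $\LL(V)$. Assume that $\eta(A)\order\eta(B)$ and that $u\in A$. By initiality $1=\mu_u(A)\le\mu_u(B)$, so $\norm{P_{B^\perp}u}$ is infinitesimal. This length bounds $|\ip{u}{w}|$ for all unit vectors $w\in B^\perp$.

Now assume the condition on unit vectors. Then $A\cap B^\perp=0$, so $A$ and $B^\perp$ do not both have finite codimension, and one of them is finite-dimensional. Neither side of the equivalence changes if $(A,B)$ is replaced by $(B^\perp,A^\perp)$. Hence we may assume that $A$ has a finite orthonormal basis $u_1,\dots,u_k$.

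Each $P_Bu_i$ is infinitely close to $u_i$: if $P_{B^\perp}u_i\ne0$, apply the condition to its normalisation. We now apply the Gram--Schmidt process to the $P_Bu_i$. Suppose that it has produced orthonormal vectors $v_j\in B$, infinitely close to $u_j$, for $j<i$. The coefficients $\ip{P_Bu_i}{v_j}$ are then infinitesimal. So the corrected vector is still infinitely close to $u_i$, and so is its normalisation $v_i$. Lemma~\ref{lem:close} now gives
\[
 \eta(A)=\eta(Ku_1)\oplus\dots\oplus\eta(Ku_k)
 =\eta(Kv_1)\oplus\dots\oplus\eta(Kv_k)\order\eta(B),
\]
which completes the proof. \qed
\end{proof}

Thus, over a Euclidean field, $\LL(V)$ has a completion only when the Hilbert space construction provides one.

\begin{corollary}\label{cor:dichotomy}
Let $V$ be an infinite-dimensional inner product space over a Euclidean ordered field $K$. The following are equivalent:
\begin{enumerate}
\item $K$ is Archimedean.
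\item $\LL(V)$ is a subalgebra of a complete orthomodular lattice.
\item $\LL(V)$ has an injective morphism into an $\omega$-complete effect algebra.
\end{enumerate}
\end{corollary}
\begin{proof}
If $K$ is Archimedean, then it is an ordered subfield of $\R$. Since finite-dimensional subspaces of $V$ have orthonormal bases, $V\otimes_K\R$ is a real inner product space. Let $\mathcal H$ be its completion, and send $A\in\LL(V)$ to the closure of $A\otimes_K\R$ in $\mathcal H$. On $\LL_F$ this map is given by
\[
 G\mapsto G\otimes_K\R,\qquad
 G\oplus F^\perp\mapsto(G\otimes_K\R)\oplus(F\otimes_K\R)^\perp.
\]
Extension of scalars is injective on subspaces of $F$, and preserves their sums, intersections and orthogonal complements in $F$. So we have an injective homomorphism into the lattice of closed subspaces of $\mathcal H$, which proves~(2).

Clearly (2) implies (3). Finally, suppose that $K$ contains an infinitesimal $\varepsilon\ne0$. Take orthonormal vectors $u$ and $w$, and let $v=\sqrt{1-\varepsilon^2}\,u+\varepsilon w$. Then $Ku\ne Kv$, but $\eta(Ku)=\eta(Kv)$ by Lemma~\ref{lem:close}. Hence (3) fails. \qed
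\end{proof}

\section{Applications}\label{sec:applications}

The three consequences below use only Sect.~\ref{sec:free}.

\subsection{Varieties and First-Order Classes}

One might hope to rescue the completion problem by adding further laws that hold in Hilbert space. No set of first-order axioms can achieve this.

\begin{theorem}\label{thm:classes}
Let $\mathcal C$ be a class of orthomodular lattices that is closed under ultraproducts. Assume that every $\LL(\Q^n)$, $n\ge1$, is isomorphic to a subalgebra of a member of $\mathcal C$. Then some member of $\mathcal C$ has no embedding into an $\omega$-complete effect algebra.
\end{theorem}
\begin{proof}
Let $U$ be a non-principal ultrafilter on the positive integers. The ultraproduct $P=\prod_U\LL(\Q^n)$ embeds into a member of $\mathcal C$, so it suffices to treat $P$.

The ultraproduct $V=\prod_U\Q^n$ is an inner product space over the corresponding ultrapower of $\Q$. By {\L}o\'s's theorem, $(F_n)_n\mapsto\prod_U F_n$ is an injective map from $P$ to the subspaces of $V$ which takes joins, meets and complements to sums, intersections and orthogonal complements. Its image contains all finite-dimensional subspaces. Thus $\LL(V)$ is isomorphic to a subalgebra of $P$. The coordinate vectors give an orthonormal sequence $(e_k)$ in $V$, and the vectors $(b_0,\dots,b_{n-1})\in\Q^n$ give an $x\in V$ with $\ip{x}{e_k}=b_k$ for all $k$. Now Corollary~\ref{cor:obstruction} applies. \qed
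\end{proof}

Let $\mathcal H$ be an infinite-dimensional real or complex Hilbert space. Since $\mathcal H\cong\Q^n\otimes_\Q\mathcal H$, the map $F\mapsto F\otimes_\Q\mathcal H$ makes $\LL(\Q^n)$ a subalgebra of the lattice of closed subspaces of $\mathcal H$. So the theorem applies to every variety of orthomodular lattices that contains this lattice. The proof also shows that this complete lattice has an ultrapower with no completion. In particular, having a completion is not a first-order property.

\subsection{A Lattice with Only Trivial Complete Images}

The lattice of Theorem~\ref{thm:main} has a homomorphism onto the two-element Boolean algebra. A small modification removes all such maps.

\begin{corollary}
There is a countable orthomodular lattice with $0\ne1$ that has no homomorphism into any $\sigma$-complete orthomodular lattice with $0\ne1$.
\end{corollary}
\begin{proof}
Take the horizontal sum~\cite{Kalmbach} of the lattice of Theorem~\ref{thm:main} and the four-element Boolean algebra. That is, add elements $p$ and $p'$ that are comparable only with themselves, $0$ and $1$. The result is orthomodular. A homomorphism $h$ from it to a $\sigma$-complete orthomodular lattice identifies two distinct elements $a$ and $b$, by Theorem~\ref{thm:main}. So it sends $c=(a\vee b)\wedge(a\wedge b)'$ to $0$, and $c\ne0$ by orthomodularity. If $c=1$, we are done. Otherwise choose $q\ne0,1$ in the summand that does not contain $c$. Then $c\vee q=c\vee q'=1$, so $h(q)=h(q)'=1$, and hence $0=1$ in the target. \qed
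\end{proof}

\subsection{Baer \texorpdfstring{$*$}{*}-Rings}

A ring with involution is \emph{$*$-regular} if it is von Neumann regular and $a^*a=0$ implies $a=0$. It is a \emph{Baer $*$-ring} if the right annihilator of every subset is generated by a projection. The projections of a Baer $*$-ring form a complete orthomodular lattice, in which $p\order q$ means $p=pq$, the complement of $p$ is $1-p$, and the join of two orthogonal projections is their sum~\cite{Berberian}.

\begin{corollary}
There is a countable $*$-regular ring that has no injective unital $*$-homomorphism into a Baer $*$-ring.
\end{corollary}
\begin{proof}
Let $V$ be as in the proof of Theorem~\ref{thm:main}. Let $R$ consist of the linear operators on $V$ that, for some finite-dimensional $F$, map $F$ into itself and act as a scalar on $F^\perp$. With the adjoint as involution, $R$ is the directed union of the $*$-regular rings $\operatorname{End}(F)\times K$, so it is $*$-regular. It is countable and contains every $P_A$.

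If $f$ is a unital $*$-homomorphism from $R$ to a Baer $*$-ring, then $A\mapsto f(P_A)$ makes the projections of that ring a completion algebra over $\LL(V)$. By Corollary~\ref{cor:obstruction} we have $f(P_{Ke_0})\order1-f(P_{Kx})$. Hence $f$ sends the non-zero operator $P_{Ke_0}P_{Kx}$ to $0$. \qed
\end{proof}

\section{Discussion and Further Work}\label{sec:discussion}

We have answered the completion problem for orthomodular lattices in the negative. The derivation in Sect.~\ref{sec:free} uses orthogonal sums, cancellation and finitely many suprema of the form $[X]$. It never forms a meet or a non-orthogonal join in the completion, which is why it also applies to orthomodular posets and effect algebras.

Corollary~\ref{cor:dichotomy} needs some hypothesis on the field. Keller constructed an infinite-dimensional inner product space over a non-Archimedean ordered field whose orthogonally closed subspaces do form a complete orthomodular lattice~\cite{Keller}. That space contains no infinite orthonormal sequence. We do not have a description of all spaces $V$ for which $\LL(V)$ has a completion. Note also that Theorem~\ref{thm:order} describes the order only on the image of $\eta$, and not on the whole free completion.

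Our obstruction already appears for countable suprema, so it says nothing about whether every $\sigma$-complete orthomodular lattice embeds into a complete one. A natural first step would be to add constructors for suprema of longer chains, and to look for a counterpart of Lemma~\ref{lem:delay}.

\end{document}
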